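# Convex hypersurfaces contracting by powers of $\sigma_k$: round points without pinching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth closed strictly convex hypersurface in $\mathbb R^{n+1}$ contracts to a round point under the flow with speed $\sigma_k^\alpha$, $1\le k\le n-1$, whenever $\alpha$ exceeds a constant depending only on $n$. We prove the same for $1<\alpha<(k+2+\sqrt{k^2+4})/(2k)$ in every dimension. No pinching or symmetry is assumed. In particular, convex hypersurfaces become round under the $H^2$-flow and under all sufficiently high powers of the mean curvature.

## 1. Introduction

Let $M_0\subset\mathbb R^{n+1}$, $n\ge2$, be the smooth boundary of a convex body. Assume that it is strictly convex, meaning that its principal curvatures $\kappa_i$ are positive. Put $E_j=\binom nj^{-1}\sigma_j(\kappa)$ and consider the flow
$$\partial_tX=-\Phi\,\nu,\qquad \Phi=E_k^\alpha,\qquad p:=k\alpha, \tag{1.1}$$
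where $\nu$ is the outer normal. The solution $M_t=\partial K_t$ stays smooth and strictly convex, and it contracts to a point $x_*$ at a finite time $T$ ([GHL, Theorem 1.1 and Remark 5.1(2)]; see also [AMZ]). We say that it *contracts to a round point* if $(M_t-x_*)/R(t)$ converges smoothly to the unit sphere, where
$$R(t)=\big((p+1)(T-t)\big)^{1/(p+1)}.$$

The basic question is whether this happens for every $M_0$ when $p\ge1$. The answer is yes for $p=1$, by Huisken [Hu] and Andrews [A3]. It is also yes for $k=n$, by Andrews [A2], Guan–Ni [GN], Andrews–Guan–Ni [AGN] and Brendle–Choi–Daskalopoulos [BCD]. For $k<n$ and $p>1$, the following was known.

* **Pinched data.** Sufficiently pinched hypersurfaces become round: Schulze [Sc], Alessandroni–Sinestrari [AS], Andrews–McCoy [AM]. For $k=2$, it is conjectured in [AS] that pinching is unnecessary.
* **Symmetric data.** Axially symmetric hypersurfaces become round for $\alpha\in[1/k,c(n,k)]$: Li–Wang–Wu [LWW]. They ask whether, for each $k$, some $\alpha>1/k$ works for all convex data [LWW, Question 1].
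* **Self-similar solutions.** The closed strictly convex ones are spheres: Gao–Li–Ma [GLM].
* **Weighted speeds.** Arbitrary data become round if the speed is multiplied by a radial weight vanishing to order at least $1+p$ at a fixed interior point. See Li–Sheng–Wang [LSW] and, for $h$-convex hypersurfaces of hyperbolic space, Sheng–Sheng–Yang [SSY]. The weight supplies a maximum principle for the rescaled radius, which (1.1) lacks.
* **Arbitrary data, no weight.** To our knowledge only two cases were settled. Schulze and Schnürer [Sc, Appendix] treated $n=2$, $k=1$, $\alpha\le5$. Very recently Luo–Wei–Zhang–Zhou [LWZZ] treated the single exponent $\alpha=1$, for $2\le k\le n-1$.

We settle the question for all large exponents, and for a dimension-free interval of exponents.

**Theorem 1.** *For each $n\ge2$ there is $\alpha_*(n)$ with the following property. If $1\le k\le n-1$ and $\alpha\ge\alpha_*(n)$, then every smooth closed strictly convex hypersurface in $\mathbb R^{n+1}$ contracts to a round point under (1.1).*

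**Theorem 2.** *The same conclusion holds for all $n\ge2$, $1\le k\le n-1$ and*
$$1<\alpha<\alpha_k:=\frac{k+2+\sqrt{k^2+4}}{2k}.$$

The constant $\alpha_*(n)$ does not depend on $M_0$. Theorem 1 is new even for surfaces in $\mathbb R^3$. In Theorem 2 we have $\alpha_k>1+1/k$ and $\alpha_1=(3+\sqrt5)/2$. Either theorem answers Question 1 of [LWW] for $k=1$, the case not covered by [LWZZ].

We do not settle the whole problem. For $k<n$ the bounded ranges $1/k<\alpha<1$ and $\alpha_k\le\alpha<\alpha_*(n)$ are not treated, and $\alpha_*(n)$ is not explicit.

**Method.** Theorem 2 comes from a new entropy which contains the Harnack quantity as a factor (Section 5). Theorem 1 uses the isoperimetric ratio, as Gage [Ga] did for curves. In higher dimensions this ratio is not monotone, since it increases along very long capped cylinders. We show that for large $\alpha$ it can increase only when the body is extremely elongated (Section 6). We then show that, at late times, the body is not that elongated whenever the ratio is near its running maximum (Section 7).

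## 2. Preliminaries

Throughout, $1\le k\le n-1$ and $\alpha>1$. We write
$$N=n-k,\qquad q=p-1,\qquad F=E_k^{1/k},\qquad \tau=T-t .$$
The second fundamental form is $h$, its inverse is $r$, and $r_i=1/\kappa_i$. The support function is $u=X\cdot\nu$. On $S^n$ we use the connection $\bar\nabla$ and the measure $dz=E_n\,d\mu$. Unless stated otherwise, $c$, $C$ and the constants implicit in $\asymp$ depend only on $n$.

### Evolution equations

Let $A^{ij}=\partial\Phi/\partial h_{ij}$, so that $A^{ij}h_{ij}=p\Phi$. Put
$$y=\nabla\log\Phi,\qquad Z=A^{ij}(h^2)_{ij},\qquad \mathcal H=\partial_t-A^{ij}\nabla_i\nabla_j,\qquad \Box=\mathcal H-2A(y,\nabla\,\cdot\,),$$
and $|\cdot|_A^2=A(\cdot,\cdot)$. The standard equations (see [AMZ]) are $\partial_td\mu=-\Phi H\,d\mu$ and
$$\mathcal HX=q\Phi\nu,\quad \mathcal H\nu=Z\nu,\quad \mathcal H\Phi=Z\Phi,\quad \mathcal Hh^i_j=\ddot\Phi(\nabla^ih,\nabla_jh)+Zh^i_j-q\Phi(h^2)^i_j. \tag{2.1}$$
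For any function $v$ it follows that
$$\Box(v/\Phi)=(\mathcal Hv-Zv)/\Phi. \tag{2.2}$$
The Newton tensors are divergence free, so $\nabla_jA^{ij}=(1-1/\alpha)A^{ij}y_j$.

### The Harnack inequality

We recall Andrews' computation [A1]. The time derivative of $\log\Phi$ at fixed normal is
$$P=\partial_t\log\Phi-\Phi\,r(y,y).$$
As a function of $r$, the speed is $\Psi=F_*^{-p}$, where $F_*(r)=1/F(r^{-1})$ is concave. Differentiate $\partial_tu=-\Psi(\bar\nabla^2u+u\bar g)$ twice in time. This shows that $\Phi P$ solves the linearized equation with source $\ddot\Psi(\partial_tr,\partial_tr)\ge\frac{p+1}p\Phi P^2$. In the normal parametrization the linearized operator is $\mathcal H-Z$. Hence $\Box P\ge\frac{p+1}pP^2$ by (2.2). The maximum principle now gives
$$\hat P:=P+\frac p{(p+1)t}>0,\qquad \Box\log\hat P\ge\frac{p+1}pP-\frac1t. \tag{2.3}$$

Thus $t^{p/(p+1)}\Phi(z,t)$ increases for each fixed normal $z$. For $T/2\le t_1<t_2<T$ we get
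$$\tfrac12\Phi(z,t_1)\le\frac{u(z,t_1)-u(z,t_2)}{t_2-t_1}\le2\Phi(z,t_2). \tag{2.4}$$
Let $t_2\to T$, and then integrate the resulting bound in time. For times at least $T/2$ this gives
$$\Phi\le\frac{2(u-x_*\cdot\nu)}\tau,\qquad K_{t_2}-x_*\supset\Big(\frac{T-t_2}{T-t_1}\Big)^2(K_{t_1}-x_*). \tag{2.5}$$

### Convex bodies

We refer to [S2]. Let $V_j$ be the mixed volume of $j$ copies of $K$ and $n+1-j$ unit balls, so that $V_{n+1}$ is the volume. Then
$$(n+1)V_j=\int E_{n-j}\,d\mu=\int uE_{n+1-j}\,d\mu,\qquad \int E_j\,\nu\,d\mu=0,$$
whenever the indices are in range. Under an outward normal variation $v$, the derivative of $V_j$ is $\frac j{n+1}\int vE_{n+1-j}\,d\mu$. By the Alexandrov–Fenchel inequalities, $V_j/V_{j+1}$ is nondecreasing in $j$. The scale-invariant ratio
$$J=V_{N+1}^{\,n+1}\big/V_{n+1}^{\,N+1}$$
is minimized exactly by balls.

The curvature measures $E_k\,d\mu$ and $d\mu$ extend weakly continuously to all convex bodies. Schneider [S1] proved that they are proportional, for a body with interior points, only if the body is a ball. As in Andrews–Wei [AW], we use the following consequence.

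**(S)** *If smooth convex bodies converge to a body $K$ with interior points, and $\int|E_k-1|\,d\mu\to0$ along the sequence, then $K$ is a unit ball.*

Let $\mathcal E$ be the John ellipsoid of $K$, with semi-axes $a_1\ge\dots\ge a_{n+1}$. *John coordinates* are centred at the centre of $\mathcal E$, with the axis $a_i$ along $e_i$. In these coordinates $\mathcal E\subset K\subset(n+1)\mathcal E$, and $u\ge a_i|\nu_i|$ for every $i$. If a translate of $K'$ lies in $K$, then $a_j(K')\le(n+1)a_j(K)$. Put
$$b=a_{N+1},\qquad \ell=(a_{N+2}\cdots a_{n+1})^{1/k}\le b.$$
Since $V_j\asymp a_1\cdots a_j$, we have
$$J\asymp\prod_{j\le N+1}(a_j/\ell)^k,\qquad V_{n+1}\asymp J^{1/k}\ell^{\,n+1}. \tag{2.6}$$
In particular, a bound on $J$ or on $a_1/\ell$ gives a bound on $a_1/a_{n+1}$.

## 3. Two pointwise inequalities

**Lemma 3.** *Let $U=\Phi\operatorname{tr}r$. Then*
$$\Box\log U\le nq\,\Phi^2/U, \tag{3.1}$$
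$$\Box\log(\Phi^n/E_n)\le q\Phi H-\Phi\,r(y,y)-(k-2/\alpha)|y|_A^2. \tag{3.2}$$

Inequality (3.1) also follows from the Codazzi inequality of [LWZZ, Proposition 3.1]. We give a proof that treats both inequalities together.

*Proof.* Work in a principal frame. Let $I$ be a random $k$-element subset of $\{1,\dots,n\}$, chosen with probability $\prod_{j\in I}\kappa_j/\sigma_k$. Put $\pi_i=\Pr(i\in I)$ and $\pi_{ij}=\Pr(i,j\in I)$. Then $A^{ii}=\alpha\Phi\pi_ir_i$. The tensor $Q_{ijl}=\sqrt{r_ir_jr_l}\,\nabla_ih_{jl}$ is totally symmetric.

Fix $i$ and write
$$\theta=\pi_i\in(0,1),\qquad \zeta_j=Q_{ijj},\qquad \xi=\sum_j\pi_j\zeta_j=\sqrt{r_i}\,y_i/\alpha .$$
Differentiating $\sigma_k^\alpha$ twice gives
$$\frac{r_i\ddot\Phi(\nabla_ih,\nabla_ih)}{\alpha\Phi}=B_i-\sum_{j\ne l}\pi_{jl}Q_{ijl}^2,\qquad B_i=\sum_{j\ne l}\pi_{jl}\zeta_j\zeta_l+(\alpha-1)\xi^2. \tag{3.3}$$

For $j\neq i$, define $v_j,w_j,d_j$ by
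$$v_j=\Pr(j\in I\mid i\in I),\qquad v_j+w_j=\Pr(j\in I\mid i\notin I),\qquad v_j+w_j+d_j=1.$$
Newton's inequality $\sigma_{k-1}^2\ge\sigma_k\sigma_{k-2}$, in the variables other than $\kappa_i,\kappa_j$, says that $w_j\ge0$. Moreover
$$\sum w_j=1,\qquad \sum d_j=N-1,\qquad \pi_j=v_j+(1-\theta)w_j,\qquad \pi_{ij}=\theta v_j.$$
Set $\bar\zeta=\sum w_j\zeta_j$ and $\Delta=\zeta_i-\bar\zeta$. The conditional means of $\sum_{j\in I}\zeta_j$, given $i\in I$ and given $i\notin I$, differ by $\Delta$. So the variance of this sum is at least $\theta(1-\theta)\Delta^2$. That is,
$$B_i\ge\alpha\xi^2+\theta(1-\theta)\Delta^2-\sum_j\pi_j\zeta_j^2. \tag{3.4}$$

*Proof of (3.2).* By (2.1) and (3.3), $\mathcal H\log E_n=nZ-q\Phi H+\alpha\Phi\,\mathcal T$, where
$$\mathcal T=\sum_i\Big(B_i-\sum_{j\ne l}\pi_{jl}Q_{ijl}^2\Big)+\sum_{i,j,l}\pi_jQ_{ijl}^2.$$
Terms with three distinct indices are nonnegative, because $\pi_{jl}\le\pi_j$. Group the remaining terms according to the variables $Q_{ijj}$ with $i$ fixed. The $i$-th group is
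$$\mathcal T_i=B_i+\theta\sum_j\zeta_j^2+2\sum_{j\ne i}(\pi_j-\pi_{ij})\zeta_j^2.$$
We have $\theta+\pi_j-2\pi_{ij}=w_j+\theta d_j+(1-\theta)v_j$. So (3.4) and Jensen's inequality give
$$\mathcal T_i\ge\alpha\xi^2+\theta(1-\theta)\Delta^2+\bar\zeta^2+\theta\sum d_j\zeta_j^2 .$$
Bound $\Delta^2$ and each $\zeta_j^2$ from below by the tangent line at $\alpha\xi$, and $\bar\zeta^2$ by the tangent line at $\theta\alpha\xi$. Since $(1-\theta)\Delta+\bar\zeta+\sum d_j\zeta_j=\sum_j\zeta_j-\xi$, we obtain
$$\mathcal T_i\ge\alpha\xi^2+2\theta\alpha\xi\Big(\sum_j\zeta_j-\xi\Big)-N\theta\alpha^2\xi^2 .$$
Here $\sum_j\zeta_j=\sqrt{r_i}\,\nabla_i\log E_n$. Summing over $i$,
$$\alpha\Phi\,\mathcal T\ge\Phi\,r(y,y)+2A(y,\nabla\log E_n)-(N+2/\alpha)|y|_A^2.$$
Together with $\Box\log\Phi=Z-|y|_A^2$, this proves (3.2).

*Proof of (3.1).* In the same way, $\mathcal H\operatorname{tr}r=nq\Phi-Z\operatorname{tr}r-\alpha\Phi\,\mathcal S$, where
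$$\mathcal S=\sum_ir_i\Big(B_i-\sum_{j\ne l}\pi_{jl}Q_{ijl}^2\Big)+2\sum_{i,j,l}r_i\pi_jQ_{ijl}^2 .$$
Again the terms with distinct indices are nonnegative. The $i$-th group is
$$\mathcal S_i=r_i\Big(B_i+2\sum_{j\ne i}\pi_j\zeta_j^2\Big)+2\theta\sum_jr_j\zeta_j^2+2\sum_{j\ne i}r_j(\pi_j-\pi_{ij})\zeta_j^2 .$$
The definition of the probabilities gives
$$(1-\theta)r_j\ge r_j(\pi_j-\pi_{ij})=r_i(\pi_i-\pi_{ij})\ge r_i\theta w_j .$$
Let $m=\sum_jr_j\zeta_j/\operatorname{tr}r=-\sqrt{r_i}\,\nabla_i\log\operatorname{tr}r$. Then $\sum r_j\zeta_j^2=m^2\operatorname{tr}r+\sum r_j(\zeta_j-m)^2$. By (3.4) and Jensen's inequality,
$$\begin{aligned}\frac{\mathcal S_i-2\theta m^2\operatorname{tr}r}{r_i}&\ge\theta(1-\theta)\Delta^2-\theta\zeta_i^2+2\theta(\zeta_i-m)^2+(1+\theta)\bar\zeta^2+\frac{2\theta^2}{1-\theta}(\bar\zeta-m)^2\\&=\theta(1-\theta)(\Delta-m)^2+\theta\big(\zeta_i-(1+\theta)m\big)^2+\frac{1+\theta^2}{1-\theta}(\bar\zeta-\theta m)^2\ \ge0 .\end{aligned}$$
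Hence $\mathcal H\log\operatorname{tr}r\le nq\Phi/\operatorname{tr}r-Z-|\nabla\log\operatorname{tr}r|_A^2$. It follows that $\Box\log U\le nq\Phi^2/U-|\nabla\log U|_A^2$. ∎

By the maximum principle, (3.1) gives
$$\max U(t_2)\le\max U(t_1)+nq\int_{t_1}^{t_2}\max\Phi^2\,dt. \tag{3.5}$$

**Lemma 4.** *If the ratio of the circumradius $\rho_+$ to the inradius $\rho_-$ of $K_t$ tends to $1$, then $M_t$ contracts to a round point.*

*Proof.* Here constants may depend on the solution. Take $x_*=0$. Comparison with spheres gives $\rho_-\le R\le\rho_+$. By time $T$, the circumscribed ball of $K_t$ shrinks to a ball of radius $(\rho_+^{p+1}-R^{p+1})^{1/(p+1)}=o(R)$, which contains $0$. Hence $u/R\to1$ uniformly.

Now (2.5) gives $\Phi\le CR^{-p}$. Inequality (2.4), with $t_2=t$ and $R(t_1)=2R(t)$, gives $\Phi\ge cR^{-p}$. Since $p>1$, (3.5) gives $U\le CR^{1-p}$, so $\kappa_{\min}\ge c/R$. Then $\sigma_k\ge\kappa_{\max}\kappa_{\min}^{k-1}$ gives $\kappa_{\max}\le C/R$.

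After rescaling by $R$, the equation for $u$ is therefore uniformly parabolic, and it is concave in the Hessian. The Krylov and Schauder estimates bound all derivatives of $u/R$. Hence the convergence is smooth. ∎

## 4. The extinction time

We determine $\tau$ from the John axes, up to a factor $C^p$. Let $Y=\operatorname{span}(e_{N+1},\dots,e_{n+1})$, which has dimension $k+1$.

**Lemma 5.** *Let $\mathcal E$ be a centred ellipsoid with semi-axes $a_1\ge\dots\ge a_{n+1}$ along the $e_i$, and define $b,\ell$ from these axes. Let $K\supset\mathcal E$ be smooth and strictly convex, with $K\cap Y\subset9(n+1)\mathcal E$. Then at some point of $\partial K$ we have $u\le Cb$ and $F\ge c/\ell$.*

*Proof.* Let $f(\omega)$ be the support function of $K\cap Y$, and let $D(\omega)$ be the product of its principal radii. Then $\int fD\,d\omega=(k+1)|K\cap Y|\le Cb\ell^k$. On the cap $\omega_{N+1}\ge1/2$ we have $f\ge b/2$. So $D(\omega)\le C\ell^k$ for some $\omega$.

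At the corresponding point of $\partial K$, the projection of $\nu$ to $Y$ is $\lambda\omega$ with $0<\lambda\le1$. There $u=\lambda f\le C\lambda b$. For $i\le N$ we have $|\nu_i|\le u/b\le C\lambda$, so $\lambda\ge c$. The restriction of $h$ to the tangent space of the section is $\lambda$ times the second fundamental form of the section. Hence $\sigma_k\ge\lambda^k/D\ge c\ell^{-k}$. ∎

**Lemma 6.** *For $t\ge T/2$, the body $K_t$ satisfies $c^p\,b\,\ell^p\le\tau\le C^p\,b\,\ell^p$.*

*Proof.* Use John coordinates. Since $x_*\in(n+1)\mathcal E$, we have $|x_*\cdot\nu|\le(n+1)u$. So (2.5) gives
$$\Phi\le2(n+2)u/\tau. \tag{4.1}$$
Evaluating this at the point given by Lemma 5 proves the upper bound.

For the lower bound we build an inner barrier. Put $b_i=\min(a_i,b)/(n+1)$. On the box $\{|x_i|<b_i\}\subset\mathcal E$, define
$$\varphi=\sum_ib_i(\varrho_i^k-1),\qquad \varrho_i=(1-x_i^2/b_i^2)^{-1}.$$
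This function is strictly convex and proper. Its derivatives satisfy $1+|\varphi_i|\asymp\varrho_i^{k+1}$ and $0<\varphi_{ii}\le C\varrho_i^{k+2}/b_i$.

Consider a point where $b\le\varphi\le2b$. By convexity $\varphi\le x\cdot D\varphi\le b|D\varphi|$, so $|D\varphi|\ge1$. Thus $|D\varphi|\asymp\varrho^{k+1}$, where $\varrho=\max\varrho_i$. Also $b_i\varrho_i^k\le3b$ for all $i$, and in particular $\varrho_i\le C$ for $i\le N+1$. The level set through the point has
$$\sigma_k=|D\varphi|^{-k-2}\sum_{|S|=k+1}\ \sum_{i\in S}\varphi_i^2\prod_{j\in S\setminus\{i\}}\varphi_{jj}.$$
Each set $S$ contains an index at most $N+1$, and $\prod_{j\in S}b_j\ge cb\ell^k$. So each summand is at most
$$Cb_i\varrho_i^k\prod_{j\in S}\frac{\varrho_j^{k+2}}{b_j}\le C\ell^{-k}\varrho^{k(k+2)}\le C\ell^{-k}|D\varphi|^{k+1}.$$
Therefore $E_k\le C\ell^{-k}/|D\varphi|$. As $\alpha\ge1$, it follows that $E_k^\alpha|D\varphi|\le\beta:=C^\alpha\ell^{-p}$.

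So the bodies $\{\varphi\le2b-\beta(s-t)\}$ move inwards at least as fast as (1.1) prescribes, as long as $s-t\le b/\beta$. By comparison they stay inside $K_s$. Hence $\tau\ge b/\beta$. ∎

## 5. An entropy, and the proof of Theorem 2

Put
$$\beta=1-\frac1\alpha,\qquad \gamma=\frac{p\beta}{p+1}\in(0,1),\qquad G=\Phi^{\beta}\Big(\frac{\Phi^n}{E_n}\Big)^{1/q}\hat P^{-\gamma}.$$
The integral $\int G\,d\mu$ is invariant under parabolic rescaling. For $\alpha>1$, the condition $\alpha<\alpha_k$ is equivalent to $q\beta<1$. Links between entropy and Harnack estimates go back to Hamilton [Ha]. A different entropy, for $\alpha=1$, is the basis of [LWZZ].

**Proposition 7.** *Along (1.1),*
$$\frac d{dt}\Big(t^{-\gamma}\!\int G\,d\mu\Big)\le-\Big(\frac1q-\beta\Big)t^{-\gamma}\!\int G\,\Phi\sum_i(1-\pi_i)\,r_i\,y_i^2\,d\mu .$$

*Proof.* Write $G=\Phi^\beta e^\psi$. By (2.3) and (3.2),
$$\Box\psi\le\Phi H-\beta P+\frac\gamma t-\frac1q\Phi\,r(y,y)-\frac{k-2/\alpha}q|y|_A^2 .$$
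Also $\partial_t(\Phi^\beta d\mu)=\big(\beta P+\beta\Phi\,r(y,y)-\Phi H\big)\Phi^\beta d\mu$. So the terms $\Phi H$ and $\beta P$ cancel.

It remains to integrate $\partial_t\psi-\Box\psi$. Since $\nabla_j(GA^{ij})=GA^{ij}(\nabla_j\psi+2\beta y_j)$,
$$\int G\big(A^{ij}\nabla_i\nabla_j\psi+2A(y,\nabla\psi)\big)d\mu=\int G\Big(\frac2\alpha A(y,\nabla\psi)-|\nabla\psi|_A^2\Big)d\mu\le\int G\,\frac{|y|_A^2}{\alpha^2}\,d\mu .$$
We have $\alpha^{-2}-(k-2/\alpha)/q=\alpha^{-1}(1/q-\beta)$. Therefore
$$\frac d{dt}\int G\,d\mu\le\int G\Big[\frac\gamma t-\Big(\frac1q-\beta\Big)\Big(\Phi r-\frac A\alpha\Big)(y,y)\Big]d\mu .$$
Substituting $A^{ii}=\alpha\Phi\pi_ir_i$ finishes the proof. ∎

*Proof of Theorem 2.* Constants may now depend on the solution. Take $x_*=0$. By Proposition 7, $\int G\,d\mu\le C$ on $[T/2,T)$.

**Step 1: the eccentricity is bounded.** Fix $t\ge T/2$ and rescale so that $\ell(t)=1$. By (2.5), each axis varies by a bounded factor on $[t,t+\tau/2]$. By Lemma 6, $\tau\asymp b\ge1$. Double integrals in this step are taken over that time interval.

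Cauchy's projection formulas for the direction $e_{N+1}$ give
$$\int|\nu_{N+1}|\,d\mu\asymp a_1\cdots a_N,\qquad \int|\nu_{N+1}|E_k\,d\mu\asymp a_1\cdots a_N .$$
Let $m=q\beta+n+1>k$. Jensen's inequality for the measure $|\nu_{N+1}|\,d\mu$ gives $\int F^md\mu\ge c\,a_1\cdots a_N\ge c\,a_1$.

At fixed normal, $\Phi=-\partial_tu$ and $\Phi P=\partial_t\Phi$. Since $q\gamma<1$ and $t\ge\tau\ge c$, (2.5) gives
$$\iint\Phi\hat P^{q\gamma}dz\,dt\le\iint\Phi(1+\hat P)\,dz\,dt\le Ca_1 .$$
Now $F^m=G^{q/p}(\Phi\hat P^{q\gamma}E_n)^{1/p}$, so Hölder's inequality gives
$$c\,\tau a_1\le\iint F^md\mu\,dt\le C\tau^{q/p}a_1^{1/p}.$$
Hence $a_1\le C$. In the original scale this says $a_1\le C\ell$. So $a_1/a_{n+1}$ is bounded, and $\operatorname{diam}K_t\le CR(t)$.

**Step 2: every limit is a ball.** Comparing with the largest monomial of $\sigma_k$ shows that $(1-\pi_i)\kappa_i\ge c\kappa_{\min}$. Maclaurin's inequalities give $F^n/E_n\ge\max\{1,F/(n\kappa_{\min})\}$. Also
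$$r_iy_i^2=\kappa_i(\bar\nabla_i\log\Phi)^2,\qquad G\,d\mu=\Phi^\beta\hat P^{-\gamma}(F^n/E_n)^{p/q}dz .$$
So Proposition 7 implies
$$\int_{T/2}^T\!\int_{S^n}\Phi^{(1-k)/p}\,\hat P^{-\gamma}\,|\bar\nabla\Phi|^2\,dz\,dt<\infty. \tag{5.1}$$
This integral is scale invariant.

Take $t_j\to T$, rescale so that $T-t_j=1$, and fix $\varepsilon\in(0,1)$. On $[t_j,T-\varepsilon]$ we have $\Phi\le C_\varepsilon$ and $\iint\Phi\hat P\,dz\,dt\le C_\varepsilon$. By (5.1) and the Cauchy–Schwarz inequality,
$$\Big(\iint\Phi|\bar\nabla\Phi|\,dz\,dt\Big)^2\le\iint\hat P^{-\gamma}|\bar\nabla\Phi|^2dz\,dt\ \iint\Phi^2\hat P^\gamma dz\,dt\longrightarrow0 .$$
Let $\bar\Phi(t)\ge0$ be the root mean square of $\Phi$ on $S^n$. The $L^1$ Poincaré inequality gives
$$\iint(\Phi-\bar\Phi)^2\le\iint|\Phi^2-\bar\Phi^2|\to0.$$
Thus $u(\cdot,t_j)-u(\cdot,T-\varepsilon)$ differs from a constant by $o(1)$ in $L^2(S^n)$. By Step 1, $0\le u(\cdot,T-\varepsilon)\le C\varepsilon^{1/(p+1)}$.

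Since $\varepsilon$ is arbitrary, every Hausdorff limit of the rescaled $K_{t_j}$ is a ball. Its radius is positive because $\rho_+\ge R$. Lemma 4 completes the proof. ∎

## 6. An inequality of Gage type

For a smooth strictly convex body, put
$$\mathcal I=\int E_k^\alpha(E_k-1)\,d\mu,\qquad \mathcal D=\int(E_k^\alpha-1)(E_k-1)\,d\mu\ge\int(E_k-1)^2d\mu .$$

**Proposition 8.** *Let $\alpha$ be large in terms of $n$. If $V_{N+1}=V_{n+1}$ and $a_1\le p^{11n}b$, then*
$$\mathcal I\ge\min\Big\{\int E_k\,d\mu,\ \tfrac12\mathcal D\Big\}.$$

*Proof.* We may assume $\mathcal I\le\int E_k\,d\mu$. We write $o(1)$ for quantities that tend to zero as $\alpha\to\infty$, uniformly over all such bodies. Use John coordinates.

**Step 1: $E_k$ is close to $1$ on average.** Where $E_k\le1$ we have $E_k^\alpha(1-E_k)\le E_k$. Hence
$$\int E_k^\alpha(E_k-1)_+\,d\mu\le2(n+1)V_N .$$
Splitting at the level $E_k=1+\alpha^{-1/2}$ gives
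$$\int u(E_k-1)_+\,d\mu\le\alpha^{-1/2}\int u\,d\mu+C(1+\alpha^{-1/2})^{-\alpha}a_1V_N .$$
Here $a_1V_N\le C(a_1/b)V_{N+1}\le Cp^{11n}V_{n+1}$. The normalization says that $\int u(E_k-1)\,d\mu=0$. Therefore
$$\int u\,|E_k-1|\,d\mu=o(1)\,V_{n+1}. \tag{6.1}$$

**Step 2: $K$ is close to a unit ball.** Let $K_i^s$ be the image of $K$ under $x_i\mapsto sx_i$, and put $\phi_i(s)=V_{N+1}(K^s_i)/V_{N+1}(K)$. These bodies form a shadow system, so $\phi_i$ is convex [Sh]. We have $\int x_i\nu_i\,d\mu=V_{n+1}$ and $|x_i\nu_i|\le(n+1)u$. So (6.1) gives
$$\phi_i'(1)=\frac{N+1}{(n+1)V_{N+1}}\int x_i\nu_iE_k\,d\mu=\frac{N+1}{n+1}+o(1).$$

Take $i=n+1$ and $s=b/a_{n+1}$. Then $\phi_i(s)\le C$, so convexity gives $(s-1)\phi_i'(1)\le C$. Hence $b\le Ca_{n+1}$.

Take $i=1$. Then $Cb/a_1\ge\phi_1(0)\ge1-\phi_1'(1)\ge\frac1{2(n+1)}$. Hence $a_1\le Cb$.

So all axes are comparable, and by the normalization they are comparable to $1$. By (6.1), Blaschke's selection theorem and (S), we may translate $K$ so that $\sup|u-1|=o(1)$.

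**Step 3: a stability estimate.** Put
$$\delta=\int(1-E_k)\,d\mu=(n+1)(V_n-V_N),$$
so that $\mathcal I=\mathcal D-\delta$. We use Reilly's formula as in Kolesnikov–Milman [KM] and Shenfeld–van Handel [SvH].

Let $\bar u=V_{n+1}/V_n$ and $f_0=u/\bar u-1$, so that $\int f_0\,d\mu=0$. Solve $\Delta\psi=0$ in $K$ with $\partial_\nu\psi=f_0$. Reilly's formula gives
$$\begin{aligned}\int_K|D^2\psi|^2&=\int\big(2\nabla f_0\cdot\nabla\psi-h(\nabla\psi,\nabla\psi)-Hf_0^2\big)d\mu\\&\le\int\big(r(\nabla f_0,\nabla f_0)-Hf_0^2\big)d\mu=\frac{n(n+1)}{\bar u}\,(V_n-\bar uV_{n-1}).\end{aligned}$$
The last equality uses $r(\nabla u)=X^\top$ and $\operatorname{div}X^\top=n-Hu$. Since $V_{n-1}/V_n\ge V_N/V_{N+1}$, we have $\bar uV_{n-1}\ge V_N$. So $\int_K|D^2\psi|^2\le n\delta/\bar u$, and in particular $\delta\ge0$.

The body $K$ is convex and lies between the balls of radii $1/2$ and $2$. So the Poincaré and trace inequalities hold on $K$ with constants depending only on $n$. Applied to $D\psi$, they give
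$$\min_{v\in\mathbb R^{n+1}}\int(f_0-v\cdot\nu)^2d\mu\le C\delta .$$
Let $f=f_0-v\cdot\nu$ for the minimizing $v$. Then $c|v|^2\le\int(v\cdot\nu)^2\le\int f_0^2=o(1)$. So $|f|\le1/8$ for large $\alpha$.

**Step 4: conclusion.** Since $\int(1+f)(E_k-1)\,d\mu=0$, we have $\delta=\int f(E_k-1)\,d\mu$. At each point, one of two cases holds. Either $|f|\le\frac14|E_k^\alpha-1|$, or $|E_k^\alpha-1|<4|f|\le\frac12$. In the second case $|E_k-1|\le8|f|/\alpha$. Hence
$$\delta\le\frac14\mathcal D+\frac8\alpha\int f^2d\mu\le\frac14\mathcal D+\frac C\alpha\,\delta .$$
For large $\alpha$ this gives $\delta\le\mathcal D/2$, and so $\mathcal I\ge\mathcal D/2$. ∎

## 7. Elongated shapes do not persist

**Proposition 9.** *Let $\alpha$ be large in terms of $n$, and let $t_*\in[T/2,T)$. The following holds for all $t$ sufficiently close to $T$. If $J(s)\le2J(t)$ for all $s\in[t_*,t]$, then $a_1(t)\le p^{11n}b(t)$.*

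The proof localizes (3.1) to the middle of a long body. There the estimate bounds the speed by the very small curvature in the long direction. The central cross-section then hardly moves over a long time interval, which contradicts Lemma 5.

*Proof.* The symbols $a_j,b,\ell,\tau,\mathcal E$ and the John coordinates refer to the fixed time $t$. Write $\tau_s=T-s$. Let $L=L(n)\ge2$ be a constant to be fixed at the end, and put $\Lambda=L^p$. The constants $c,C$ do not depend on $L$, and $p$ is large in terms of $n$ and $L$. Define $t_0<t_1<t$ by
$$\tau_{t_0}=\Lambda^6\tau,\qquad\tau_{t_1}=\Lambda\tau .$$
For $t$ close to $T$ we have $t_0\ge t_*$. For $s\le t$ we have $K_s\supset\mathcal E$. So the proof of (4.1) gives
$$\Phi\le2(n+2)u/\tau_s\qquad\text{on }M_s,\quad s\in[t_*,t]. \tag{7.1}$$

**Step 1: a global bound for $U$.** Let $s\in[t_*,t]$. Since $b(s)\ge cb$, Lemma 6 gives $\ell(s)\le C(\tau_s/\tau)^{1/p}\ell$. By (2.6) and the hypothesis on $J$,
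$$|K_s|\le C(\tau_s/\tau)^{(n+1)/p}|\mathcal E|.$$
As $K_s$ is convex and contains $\mathcal E$, it follows that
$$K_s\subset C(\tau_s/\tau)^{(n+1)/p}\,\mathcal E. \tag{7.2}$$
For $p\ge4(n+1)$, (7.1) and (7.2) give $\Phi^2\le Ca_1^2\tau^{-1/2}\tau_s^{-3/2}$. By (3.5),
$$\max U(s)\le\max U(t_*)+Cp\,a_1^2(\tau\tau_s)^{-1/2}.$$
Since $a_1\ge cR(t)$, we have $a_1^2/\tau\to\infty$ as $t\to T$. So for $t$ close to $T$, the first term can be absorbed on $[t_0,t]$. With $U_0=Cp\,a_1^2/(\Lambda^3\tau)$ we obtain
$$U\le U_0\ \text{ at time }t_0,\qquad U\le\Lambda^3U_0\ \text{ on }[t_0,t]. \tag{7.3}$$

**Step 2: the central region.** Suppose, for a contradiction, that $a_1>p^{11n}b$. Then $a_m>p^{11}a_{m+1}$ for some $m\le N$. Split vectors as $x=x''+x'$, where $x''$ is the component in $\operatorname{span}(e_1,\dots,e_m)$. By (7.2), for $s\in[t_0,t]$,
$$|x'|\le d:=CL^{6(n+1)}a_{m+1}\ \text{ on }K_s,\qquad\text{and}\qquad d\le p^{-10}a_m .$$

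Put $\rho=\sum_{i\le m}x_i^2/a_i^2$. We work on the compact set
$$\Omega=\{(x,s):\ t_0\le s\le t,\ x\in M_s,\ \rho(x)\le1/4\}.$$
Let $u'=x'\cdot\nu$ and $\chi=u'/\Phi$. On $\Omega$ we have $\pm2x''\in\mathcal E$, so $|x''\cdot\nu|\le u/2$ and $u'\ge u/2$. With $C_0=4(n+2)$, it follows that
$$\chi\ge\tau_s/C_0,\qquad\Phi\le C_0d/\tau_s,\qquad|\nu''|\le2u'/a_m. \tag{7.4}$$

Let $\mathbf t_i$ be the principal directions. By (2.1) and (2.2),
$$\Box\chi=q|\nu'|^2-\frac2\Phi\sum_iA^{ii}\kappa_i|\mathbf t_i'|^2\ge-2p,\qquad\nabla_iu'=\kappa_i\,x'\cdot\mathbf t_i-\nu''\cdot\mathbf t_i. \tag{7.5}$$
We also have
$$\sum_iA^{ii}|\mathbf t_i'|^2\ge c\operatorname{tr}A. \tag{7.6}$$
To see this, let $\kappa_i$ be one of the $N+1$ smallest curvatures. Then $\partial\sigma_k/\partial\kappa_i$ contains the largest monomial of $\sigma_{k-1}$, so $A^{ii}\ge c\operatorname{tr}A$. The sum of $|\mathbf t_i'|^2$ over these $N+1$ indices is at least $N+1-m\ge1$.

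**Step 3: a local bound for $U$.** Set $\delta=p^{-2}$ and $\eta=p^{-3}d^{-2}$, and define
$$g=p^2\rho-\eta|x'|^2,\qquad\bar U(s)=U_0\Big(\frac{\tau_{t_0}}{\tau_s}\Big)^{1/6}+\frac{p^2d^2}{\tau_s},\qquad W=\log\frac U{\bar U}-\delta\log\frac{C_0\chi}{\tau_s}-g .$$
We claim that $W<1$ on $\Omega$.

By (7.3) and (7.4), $W\le p^{-3}$ at time $t_0$. Where $\rho=1/4$ we have $W\le3p\log L-p^2/4+p^{-3}<0$. By the maximum principle, it suffices to show that $\Box W<0$ wherever $W=1$.

At such a point $U\ge\bar U\ge p^2d^2/\tau_s$. So (3.1) and (7.4) give
$$\Box\log\frac U{\bar U}\le\Big(\frac Cp-\frac16\Big)\frac1{\tau_s}.$$
By (7.4) and (7.5),
$$\Box\Big(-\delta\log\frac{C_0\chi}{\tau_s}\Big)\le\frac C{p\,\tau_s}-\delta|\nabla\log\chi|_A^2 .$$
Since $y=\nabla\log u'-\nabla\log\chi$,
$$-\Box g=-q\Phi\,D_\nu g+\sum_iA^{ii}D^2g(\mathbf t_i,\mathbf t_i)+2A(\nabla\log u',\nabla g)-2A(\nabla\log\chi,\nabla g).$$
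On $\Omega$ we have $|Dg|\le p^2/a_m+2\eta d\le3\eta d$. By (7.4)–(7.6), the four terms are bounded as follows:
$$\begin{aligned}-q\Phi\,D_\nu g&\le3C_0p^{-2}/\tau_s,\\ \textstyle\sum_iA^{ii}D^2g(\mathbf t_i,\mathbf t_i)&\le(2p^{-15}-c)\,\eta\operatorname{tr}A,\\ 2A(\nabla\log u',\nabla g)&\le2\Big(\frac{pd}\chi+\frac{2\operatorname{tr}A}{a_m}\Big)|Dg|\le\frac{6C_0p^{-2}}{\tau_s}+12p^{-10}\eta\operatorname{tr}A,\\ -2A(\nabla\log\chi,\nabla g)&\le\delta|\nabla\log\chi|_A^2+9p^{-1}\eta\operatorname{tr}A .\end{aligned}$$
Adding these estimates gives, for large $p$,
$$\Box W\le\Big(\frac Cp-\frac16\Big)\frac1{\tau_s}+\Big(\frac Cp-c\Big)\eta\operatorname{tr}A<0 .$$
This proves the claim.

For $s\in[t_1,t]$ we have $\tau_s\bar U\le Cp\,a_1^2/\Lambda+p^2d^2\le2p^{-18}a_1^2$. Where $\rho\le p^{-2}$ we have $g\le1$. Therefore
$$U\le p^{-17}\,\frac{a_1^2}{\tau_s}\Big(\frac\chi{\tau_s}\Big)^\delta\qquad\text{for }s\in[t_1,t],\ \rho\le p^{-2}. \tag{7.7}$$

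**Step 4: the central section hardly moves.** Fix a unit vector $\omega\in Y$. For $|x_1|<a_1$, let $\Gamma(x_1,s)$ be the point of the section $K_s\cap(x_1e_1+Y)$ that maximizes $x\cdot\omega$. Put $f(x_1,s)=\Gamma\cdot\omega$. The function $f$ is smooth, positive, and concave in $x_1$.

At $\Gamma$, the projection of $\nu$ to $Y$ is $\lambda\omega$ with $\lambda>0$. There $u'=\lambda f$ and $\rho=x_1^2/a_1^2$. Both $\partial_s\Gamma$ and $\partial_1^2\Gamma$ lie in $Y$, and $|\partial_1\Gamma|\ge1$. Hence
$$-\lambda\,\partial_sf=\Phi,\qquad-\lambda\,\partial_1^2f=h(\partial_1\Gamma,\partial_1\Gamma)\ge\kappa_{\min}\ge\Phi/U .$$
For $|x_1|\le a_1/p$ and $s\in[t_1,t]$, (7.7) now gives
$$-\partial_s\log f=\frac1\chi,\qquad-\frac{\partial_1^2f}f\ge\frac1{\chi U}\ge\frac{p^{17}}{a_1^2}\Big(\frac{\tau_s}\chi\Big)^{1+\delta}.$$

By positivity and concavity, for $|x_1|\le a_1/2$ we have
$$\tfrac12f(0,s)\le f\le\tfrac32f(0,s),\qquad|\partial_1f|\le3f(0,s)/a_1.$$
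So the mean of $-\partial_1^2f/f$ over $|x_1|\le a_1/p$ is at most $6p/a_1^2$. By Jensen's inequality, the mean of $\tau_s/\chi$ is at most $3p^{-8}$. Integrating in $s$, the mean of $\log\big(f(x_1,t_1)/f(x_1,t)\big)$ is at most $3p^{-8}\log\Lambda\le1$.

It follows that $f(0,t_1)\le9f(0,t)$. Since $\omega$ was arbitrary,
$$K_{t_1}\cap Y\subset9(n+1)\mathcal E .$$

**Step 5: contradiction.** By Lemma 5, some point of $M_{t_1}$ has $u\le Cb$ and $\Phi\ge c^p\ell^{-p}$. Then (7.1) and Lemma 6 give
$$L^p\tau=\tau_{t_1}\le C^p\,b\,\ell^p\le C_1^p\,\tau,$$
where $C_1$ depends only on $n$. Choosing $L>C_1$ gives a contradiction. ∎

## 8. Proof of Theorem 1

Choose $\alpha_*(n)$ so that Propositions 8 and 9 hold for all $\alpha\ge\alpha_*(n)$ and all $k\le n-1$. Let $\lambda=(V_{n+1}/V_{N+1})^{1/k}$ and $\hat K_t=K_t/\lambda$. Then $V_{N+1}(\hat K_t)=V_{n+1}(\hat K_t)$, and the first variation formulas give
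$$\frac d{dt}\log J=-(N+1)\,\lambda^{-1-p}\,\frac{\mathcal I(\hat K_t)}{V_{n+1}(\hat K_t)}. \tag{8.1}$$
So at any time at which Proposition 9 applies, Proposition 8 applies to $\hat K_t$, and $J'(t)\le0$.

*The ratio $J$ is bounded.* Suppose not, and consider the first times after $T/2$ at which $J$ reaches large regular values. These times tend to $T$. At each of them, $J(t)=\max_{[T/2,t]}J$ and $J'(t)>0$. This contradicts the previous paragraph, with $t_*=T/2$.

*The ratio $J$ is eventually nonincreasing.* Let $J^*=\limsup_{t\to T}J\in(0,\infty)$. Choose $t_*$ with $J\le\frac43J^*$ on $[t_*,T)$. For $t$ close to $T$, Proposition 9 applies whenever $J(t)\ge\frac23J^*$, and then $J'(t)\le0$. If $J$ fell below $\frac23J^*$ at such a late time, it could never exceed that value again. This would contradict the definition of $J^*$. So Propositions 8 and 9 apply at all late times, and $J$ decreases to $J^*$.

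*The limit is the value for the ball.* From now on constants may depend on the solution. By (2.6), the axes of $\hat K_t$ are bounded above and below. Comparison with spheres gives $\lambda^{1+p}\asymp T-t$. Then (8.1) shows that
$$\int^T\frac{\mathcal I(\hat K_t)}{T-t}\,dt<\infty .$$
So $\mathcal I(\hat K_{t_j})\to0$ along some sequence $t_j\to T$. The quantity $\int E_k\,d\mu=(n+1)V_N$ is bounded below on $\hat K_t$. Hence Proposition 8 gives $\mathcal D(\hat K_{t_j})\to0$. By (S), a subsequence of translates of $\hat K_{t_j}$ converges to a ball. Thus $J^*$ is the value of $J$ on balls.

It follows that every Hausdorff limit of translates of $\hat K_t$, as $t\to T$, minimizes $J$ and is therefore a ball. So $\rho_+/\rho_-\to1$, and Lemma 4 completes the proof. ∎
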